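# Points of bounded height on pencils of anisotropic toric varieties

Claude

*Autonomous unpublished manuscript*

**Contents.** Introduction · Notation and conventions · 1. Sums of Hecke characters over a pencil · 2. Pencils of toric varieties · 3. Applications · Appendix. Linear correlations · References

## Introduction

This article counts rational points on varieties fibred over the projective line in toric varieties, when the torus is not split and the fibration degenerates.

Let $X$ be a smooth projective variety over $\mathbf Q$ with big anticanonical class, let $H$ be an anticanonical height, and for $U\subset X$ open put
$$N_U(B)=\#\{x\in U(\mathbf Q): H(x)\le B\}.$$
Manin's conjecture [FMT], with the constant of Peyre [P] and Batyrev–Tschinkel [BT1], asks for a formula
$$N_U(B)\sim \alpha(X)\,\beta(X)\,\tau\big(X(\mathbf A)^{\rm Br}\big)\,B(\log B)^{\operatorname{rk}\operatorname{Pic}X-1}. \tag{$*$}$$
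The formula does not hold for every such variety [LT]. It is known for flag varieties [FMT], toric varieties [BT1, BT2], and many other varieties with a dense orbit. Toric bundles that are Zariski locally trivial under a split torus were treated by Strauch–Tschinkel [ST] and Chambert-Loir–Tschinkel [CT].

Much less is known for a non-split torus and singular fibres. The total space need not be rational, and weak approximation can fail. The basic examples are the surfaces $x_1^2-ax_2^2=P(t)$. De la Bretèche, Browning and Peyre [BBP] proved $(*)$ for $a=-1$ and $P$ a split quartic. Woo [W] obtained an asymptotic formula for every non-square $a$ and every separable $P$ of degree 3 or 4, without identifying the constant in general. For arbitrarily many degenerate fibres over rational points, the Brauer–Manin obstruction is known to govern weak approximation [BMS, BM, HW], and there are estimates for the number of soluble fibres [LM]. To my knowledge, $(*)$ has remained open in that situation.

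We consider an anisotropic torus $T$ over $\mathbf Q$ acting faithfully on $X$, with $\dim X=\dim T+1$, and an invariant fibration $\pi:X\to\mathbf P^1$ whose singular fibres lie over rational points. There is no restriction on their number or on the splitting field of $T$.

In §3.1 we prove that *if $X(\mathbf Q)\ne\emptyset$ and the fibres of $\pi$ are reduced, then $(*)$ holds for every anticanonical height, and the rational points are equidistributed in the Brauer–Manin set.* This covers the surfaces $x_1^2-ax_2^2=P(t)$ with $P$ separable and split, of any degree.

In §3.2 we prove the conjecture for the singular Fano hypersurfaces
$$N_{K/\mathbf Q}(x_1,\dots,x_n)=P(y,z)\quad\text{in }\mathbf P^{n+1},$$
where $K$ is any number field of degree $n\ge3$ and $P$ is a product of $n$ pairwise non-proportional rational linear forms. *Such a hypersurface has $(c+o(1))B^2$ rational points of naive height at most $B$*, with an explicit $c>0$. Both results come from Theorem 2.4.3, which also allows non-reduced fibres, for a modified height. No error term is obtained.

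The proof uses harmonic analysis on the adelic torus in each fibre, followed by summation over the base, a technique found in [ST] and [CT]. Here each character produces a correlation of multiplicative functions along linear forms. Most characters are discarded by a sieve bound on absolute values, a device of Holowinsky [Ho] that Heath-Brown and Woo applied to Châtelet surfaces (see [W]). The others are evaluated by Matthiesen's theorem [M2], which rests on the work of Green, Tao and Ziegler. The surviving characters come from the Brauer group, and Ono's formula identifies the constant, as in [BT1].

Section 1 contains the analysis, Section 2 the geometry and the main theorem, and Section 3 the applications.

## Notation and conventions

The letter $\Sigma$ denotes a finite set of places of $\mathbf Q$ containing $\infty$. We write $\mathbf Z_\Sigma$ for the ring of $\Sigma$-integers and put
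$$\mathbf Q_\Sigma=\prod_{v\in\Sigma}\mathbf Q_v,\qquad |x|_\Sigma=\prod_{v\in\Sigma}|x|_v,\qquad \delta_\Sigma=\prod_{p\in\Sigma}(1-1/p).$$
For nonzero $x\in\mathbf Z_\Sigma$, the integer $|x|_\Sigma$ is the prime-to-$\Sigma$ part of $x$. A superscript $\Sigma$ omits the places of $\Sigma$. Haar measures on $\mathbf Q_v$ are the usual ones. The divisor function is $d(n)$, and Euler's function is $\varphi(n)$.

Hecke characters are unitary. One is *normalised* if it is trivial on $\mathbf R_{>0}$, embedded diagonally at the infinite places. A normalised Hecke character $\psi$ of $\mathbf Q$ has finite order, and we identify it with the Dirichlet character $p\mapsto\psi_p(p)$. If it is unramified outside $\Sigma$, then $\psi(|x|_\Sigma)=\psi_\Sigma(x)^{-1}$ for nonzero $x\in\mathbf Z_\Sigma$.

A bar denotes base change to $\overline{\mathbf Q}$.

## 1. Sums of Hecke characters over a pencil

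This section proves the estimate needed in §2.4. It involves no geometry.

### 1.1. Statement of the theorem

**1.1.1.** Fix $r\ge2$ and distinct integers $t_1,\dots,t_r$. Put
$$C=\mathbf A^1\setminus\{t_1,\dots,t_r\},\qquad \ell_0(y,z)=z,\qquad \ell_i(y,z)=y-t_iz.$$
Fix a finite set $\mathcal A=\mathcal A_*\sqcup\mathcal A_0\sqcup\dots\sqcup\mathcal A_r$, where only $\mathcal A_*$ may be empty, and a number field $E_D$ for each $D\in\mathcal A$. Put $k_i=\#\mathcal A_i$ and
$$\kappa=\sum_{i=0}^r(k_i-1),\qquad b=k_*+\kappa+1=\#\mathcal A-r,\qquad \alpha_0=\frac{\kappa!}{2^{\kappa+1}(b-1)!\prod_{i=0}^r(k_i-1)!}.$$
We assume that $\Sigma$ contains the primes that ramify in some $E_D$ or divide some difference $t_i-t_j$, and set
$$\Lambda_\Sigma=\lim_{s\to1}(s-1)^b\,\zeta^\Sigma(s)^{-r}\prod_{D\in\mathcal A}\zeta^\Sigma_{E_D}(s).$$
For $t=y/z\in C(\mathbf Q)$ in lowest terms, let $n_i(t)=|\ell_i(y,z)|_\Sigma$.

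**Definition 1.1.2.** A *configuration* is a pair $(t,\mathfrak a)$, with $t\in C(\mathbf Q)$ and $\mathfrak a=(\mathfrak a_D)_{D\in\mathcal A}$ a family of integral ideals of the fields $E_D$, prime to $\Sigma$, such that
$$\prod_{D\in\mathcal A}N\mathfrak a_D\ \text{ is squarefree},\qquad \prod_{D\in\mathcal A_i}N\mathfrak a_D=n_i(t)\quad(0\le i\le r).$$
Its height is $H(\mathfrak a)=\prod_{D\in\mathcal A_0}(N\mathfrak a_D)^2\prod_{D\in\mathcal A_*}N\mathfrak a_D$.

Let $\chi=(\chi_D)$ be a family of normalised Hecke characters of the $E_D$, unramified outside $\Sigma$, and put $\chi(\mathfrak a)=\prod\chi_D(\mathfrak a_D)$. Let $\Psi_i$ be the set of Hecke characters $\psi$ of $\mathbf Q$ such that $\chi_D=\psi\circ N_{E_D/\mathbf Q}$ for all $D\in\mathcal A_i$. It is finite, and its elements are normalised and unramified outside $\Sigma$.

If $\chi_D=1$ for all $D\in\mathcal A_*$, let $\Psi(\chi)$ be the set of $(\psi_i)\in\prod_{i=0}^r\Psi_i$ with $\prod\psi_i=1$. Otherwise let $\Psi(\chi)=\emptyset$. For $g\in C_c(C(\mathbf Q_\Sigma))$ put
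$$I(g,\chi)=\sum_{\psi\in\Psi(\chi)}\int_{C(\mathbf Q_\Sigma)}g(t)\prod_{i=1}^r\psi_{i,\Sigma}(t-t_i)^{-1}\,dt .$$

**Theorem 1.1.3.** *There are numbers $\sigma_p=1+O(p^{-2})$, independent of $\Sigma$, $g$ and $\chi$, such that, with $\sigma_\Sigma=\prod_{p\notin\Sigma}\sigma_p$,*
$$\lim_{B\to\infty}\frac1{B(\log B)^{b-1}}\sum_{\substack{(t,\mathfrak a)\\ H(\mathfrak a)\le B}}g(t)\chi(\mathfrak a)=\alpha_0\,\sigma_\Sigma\,\Lambda_\Sigma\,I(g,\chi).$$

### 1.2. Two lemmas

Let $q(n)$ be the squarefull part of $|n|$. For $\mathbf z\in\mathbf Z^2$ with all $\ell_i(\mathbf z)\neq0$, put
$$|\mathbf z|=\max_i|\ell_i(\mathbf z)|,\qquad J(\mathbf z)=\max_i\ \frac{q(\ell_i(\mathbf z))\,|\mathbf z|}{|\ell_i(\mathbf z)|}\ \ge 1 .$$

**Lemma 1.2.1.** *Let $F_0,\dots,F_r$ be multiplicative, with $0\le F_i(n)\le d(n)^A$. For $Y\ge2$,*
$$\sum_{|\mathbf z|\le Y}J(\mathbf z)^{1/4}\prod_{i=0}^rF_i(|\ell_i(\mathbf z)|)\ll_A Y^2\exp\Big(\sum_{i=0}^r\sum_{p\le Y}\frac{F_i(p)-1}p\Big).$$

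*Proof.* We use the linear case of Henriot's theorem [He]. Let $Q_i$ be finitely many pairwise non-proportional primitive linear polynomials, with bounded leading coefficients and constant terms $O(Y)$. Let $\Delta>0$ be the product of their resultants, up to sign. Omitting zeros of the $Q_i$, one has
$$\sum_{|a|\le Y}\prod_iF_i(|Q_i(a)|)\ll Y\Big(\frac{\Delta}{\varphi(\Delta)}\Big)^{A'}\exp\Big(\sum_i\sum_{p\le Y}\frac{F_i(p)-1}p\Big),$$
where $A'$ depends only on $A$ and the number of polynomials.

We may increase $F_i(p^k)$ to $(k+1)^A$ at the primes dividing a difference of the $t_i$. Bound the maximum defining $J^{1/4}$ by a sum, and consider the term of index $j$. On the line $\ell_j=n$, the other $\ell_i$ are linear polynomials in one integer variable. Their contents divide differences of the $t_i$, so can be removed at the cost of a bounded factor. Their resultants are fixed nonzero multiples of $n$.

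After applying Henriot's bound on each line, it remains to sum $(Y/n)^{1/4}F(n)$ over $1\le n\le Y$, where
$$F(n)=F_j(n)\,q(n)^{1/4}(n/\varphi(n))^{A'}.$$
This multiplicative function is bounded at primes and satisfies $\sum_p\sum_{k\ge2}F(p^k)p^{-k}\log p^k\ll1$. Hence [HT, Theorem 01] gives
$$\sum_{n\le Z}F(n)\ll \frac Z{\log 2Z}\exp\Big(\sum_{p\le Y}\frac{F_j(p)}p\Big)\qquad(1\le Z\le Y).$$
Dyadic summation finishes the proof. ∎

For $i\in\{*,0,\dots,r\}$ and $n$ squarefree and prime to $\Sigma$, let $f_i(n)$ be the sum of $\prod_{D\in\mathcal A_i}\chi_D(\mathfrak a_D)$ over the families with $\prod_{D\in\mathcal A_i}N\mathfrak a_D=n$. Put $f_i(n)=0$ for all other $n$. Write $\rho_i$ for $f_i$ when $\chi=1$. These functions are multiplicative, $|f_i|\le\rho_i$, and $\sum_{p\le Y}\rho_i(p)/p=k_i\log\log Y+O(1)$.

**Lemma 1.2.2.** *For $0\le i\le r$, one of the following holds.*

(a) *The series $\sum_p(\rho_i(p)-|f_i(p)|)/p$ diverges, and $\Psi_i=\emptyset$.*

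(b) *The characters $\chi_D$, $D\in\mathcal A_i$, have finite order, and $|f_i(p)|=\rho_i(p)$ for all $p$.*

*Proof.* Regard $(\chi_D)_{D\in\mathcal A_i}$ as a character $\chi_E$ of the idele classes of the étale algebra $E=\prod_{D\in\mathcal A_i}E_D$. Let $N_1,N_2:E\otimes E\to E$ be the two norms, and put $\xi=(\chi_E\circ N_1)/(\chi_E\circ N_2)$. Above $p\notin\Sigma$, the primes $\mathfrak P$ of degree one of $E\otimes E$ correspond to ordered pairs of such primes of $E$. Thus
$$\rho_i(p)^2-|f_i(p)|^2=\sum_{N\mathfrak P=p}\big(1-\operatorname{Re}\xi(\mathfrak P)\big).$$

If $\xi\neq1$, then $\Psi_i=\emptyset$. On some factor of $E\otimes E$, the $L$-function of $\xi$ has no pole at $1$, so the sum over $p$ of the right side divided by $p$ diverges. As $\rho_i(p)$ is bounded, (a) holds.

If $\xi=1$, then $|f_i(p)|=\rho_i(p)$. Evaluating $\xi$ at $x\otimes1$ gives $\chi_E(x)^{[E:\mathbf Q]}=\chi_E(N_{E/\mathbf Q}x)$. The restriction of $\chi_E$ to the ideles of $\mathbf Q$ is normalised, so it has finite order. This gives (b). ∎

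### 1.3. Proof of the theorem

In this subsection, $y$ runs over $\mathbf Z_\Sigma$ and $z$ over the positive integers prime to $\Sigma$. Put
$$K(Y)=\sum_{z\le Y}\sum_yg(y/z)\prod_{i=0}^rf_i(|\ell_i(y,z)|_\Sigma),\qquad \mathcal M_\Sigma(B;g)=\sum_{n\le B}f_*(n)K\big(\sqrt{B/n}\big).$$
The sum in the theorem is the part of $\mathcal M_\Sigma(B;g)$ in which $n\prod_i|\ell_i(y,z)|_\Sigma$ is squarefree. We first evaluate $\mathcal M_\Sigma$ and then impose this condition.

On the support of $g$, the number $y$ has bounded denominator and $|y|\ll z$. So Lemma 1.2.1 applies after multiplying $(y,z)$ by a fixed $\Sigma$-unit. In particular, if $0\le F_i\le d^A$ and $F_i(p)\le\rho_i(p)+O(p^{-1/2})$, then
$$\sum_{z\le Y}\sum_y|g(y/z)|\prod_iF_i(|\ell_i(y,z)|_\Sigma)\ll Y^2(\log 2Y)^\kappa. \tag{1.3.1}$$

*Step 1: the unrestricted sum.* Let $c_i=\lim_{s\to1}(s-1)^{k_i}\sum_n\rho_i(n)n^{-s}$. We claim that $K(Y)=(c+o(1))Y^2(\log Y)^\kappa$, where
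$$c=\frac{\prod_{p\notin\Sigma}\gamma_p}{2\delta_\Sigma^{\,r}}\prod_{i=0}^r\frac{c_i}{(k_i-1)!}\sum_{\substack{\psi_i\in\Psi_i\\ \prod\psi_i=1}}\int g(t)\prod_{i=1}^r\psi_{i,\Sigma}(t-t_i)^{-1}dt. \tag{1.3.2}$$
Here $\gamma_p=1+O(p^{-2})$ is defined in the appendix and does not depend on $\chi$.

If some $i$ is in case (a) of Lemma 1.2.2, then $c=0$ and the claim follows from Lemma 1.2.1.

Suppose every $i$ is in case (b). By (1.3.1) we may take for $g$ the indicator function of a product of a real interval and of $p$-adic balls, relatively compact in $C(\mathbf Q_\Sigma)$. We may also discard the range $z\le\varepsilon Y$. The $p$-adic conditions on $(y,z)$ define a finite union of cosets of $Q'\mathbf Z^2$, where $Q'$ is a high power of $\prod_{p\in\Sigma}p$. On each coset, within the real region of summation, $|\ell_i|_\Sigma$ is a fixed $\Sigma$-unit times $\ell_i$.

Proposition A.2 applies to each coset. Adding the results gives the constant
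$$\prod_{p\notin\Sigma}\gamma_p\prod_{i=0}^r\frac{c_i}{\delta_\Sigma(k_i-1)!}\sum_{\psi_i\in\Psi_i}\iint g(y/z)\prod_{i=0}^r\psi_{i,\Sigma}(\ell_i(y,z))^{-1}dy\,dz,$$
where $y\in\mathbf Q_\Sigma$ and $z\in(0,1]\times\prod_{p\in\Sigma}\mathbf Z_p^\times$. Substitute $y=tz$. The integral over $z$ equals $\delta_\Sigma/2$ if $\prod\psi_i=1$, and vanishes otherwise. This proves (1.3.2).

The Dirichlet series of $f_*$ is $\prod_{D\in\mathcal A_*}L^\Sigma(s,\chi_D)$ times an Euler product that converges absolutely for $\operatorname{Re}s>1/2$. Hence
$$\sum_{n\le Z}\frac{f_*(n)}n=\Big(\frac{c_*'}{k_*!}+o(1)\Big)(\log Z)^{k_*},$$
where $c'_*=c_*$ if all these characters are trivial, and $c'_*=0$ otherwise. Partial summation gives
$$\lim_{B\to\infty}\frac{\mathcal M_\Sigma(B;g)}{B(\log B)^{b-1}}=\frac{c\,c_*'\,\kappa!}{2^\kappa(b-1)!}=\alpha_0\,\sigma'_\Sigma\,\Lambda_\Sigma\,I(g,\chi). \tag{1.3.3}$$
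Here $\sigma'_\Sigma$ is a product over $p\notin\Sigma$ of factors $1+O(p^{-2})$.

*Step 2: finitely many primes.* Let $\Sigma'\supset\Sigma$. Let $\mathcal M'$ be the part of $\mathcal M_\Sigma(B;g)$ in which $p^2\nmid n\prod_i|\ell_i|_\Sigma$ for all $p\in\Sigma'\setminus\Sigma$. Separating the ideal factors above these primes gives
$$\mathcal M'=\sum_{\mathfrak b}\chi(\mathfrak b)\,\mathcal M_{\Sigma'}\big(B/H(\mathfrak b);\,g\otimes\mathbf 1_{C_{\mathfrak b}}\big).$$
The family $\mathfrak b=(\mathfrak b_D)$ runs over those whose total norm is a squarefree product of primes of $\Sigma'\setminus\Sigma$. The compact open set $C_{\mathfrak b}\subset\prod_{p\in\Sigma'\setminus\Sigma}C(\mathbf Q_p)$ is defined at $p$ by:

- $v_p(t-t_i)=1$, if $p\mid N\mathfrak b_D$ for some $D\in\mathcal A_i$ with $i\ge1$;
- $v_p(t)=-1$, if $p\mid N\mathfrak b_D$ for some $D\in\mathcal A_0$;
- $v_p(t-t_i)=0$ for all $i\geq 1$, otherwise.

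For $\psi\in\Psi(\chi)$ and $t\in C_{\mathfrak b}$ we have $\prod_p\prod_{i\ge1}\psi_{i,p}(t-t_i)=\chi(\mathfrak b)$. So (1.3.3), applied with $\Sigma'$, gives
$$\lim_{B\to\infty}\frac{\mathcal M'}{B(\log B)^{b-1}}=\alpha_0\Lambda_\Sigma I(g,\chi)\,\sigma'_{\Sigma'}\prod_{p\in\Sigma'\setminus\Sigma}\sigma_p,$$
where
$$\sigma_p=\frac{(1-\frac rp)\big(1+\frac{\rho_*(p)}p\big)+(1-\frac1p)\sum_{i=0}^r\frac{\rho_i(p)}p}{(1-\frac1p)^{r}\prod_D\zeta_{E_D,p}(1)}=1+O(p^{-2}).$$

*Step 3: large primes.* Suppose $\Sigma'$ contains all primes up to $w$. In a nonzero term of $\mathcal M'$ that is absent from the sum in the theorem, some prime $p>w$ divides two of the numbers $n,|\ell_0|_\Sigma,\dots,|\ell_r|_\Sigma$.

If $p$ divides two of the $|\ell_i|_\Sigma$, it divides $y$ and $z$. Since $\rho_i(pm)\ll\rho_i(m)$, dividing $(y,z)$ by $p$ and using (1.3.1) bounds these terms by $O(p^{-2}B(\log B)^{b-1})$.

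If $p\mid n$, then $k_*\ge1$, and the sum over such $n$ is $O(B(\log B)^{k_*-1}/pz^2)$. Moreover
$$\sum_{p>w,\ p\,\mid\,\prod|\ell_i|_\Sigma}\frac1p\le w^{-1/2}\prod_i\prod_{p\,\mid\,|\ell_i|_\Sigma}(1+p^{-1/2}).$$
By (1.3.1), applied in dyadic ranges of $z$, these terms contribute $O(w^{-1/2}B(\log B)^{b-1})$.

Letting $B$ and then $w$ tend to infinity proves the theorem. ∎

## 2. Pencils of toric varieties

### 2.1. Preliminaries

**2.1.1. Hypotheses.** Let $T$ be a nontrivial anisotropic torus over $\mathbf Q$, acting faithfully on a smooth, projective, geometrically integral variety $X$ of dimension $\dim T+1$, with $X(\mathbf Q)\ne\emptyset$. Let $\pi:X\to\mathbf P^1$ be a $T$-invariant morphism with geometrically integral generic fibre, smooth over the complement $C$ of finitely many rational points $t_0,\dots,t_r$.

After adding points and changing the coordinate, we may assume that $r\ge2$, that $t_0=\infty$, and that the other $t_i$ are integers. Put $X_i=\pi^*(t_i)$.

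The generic fibre is a toric variety. The *boundary divisors* are the $T$-stable prime divisors dominating $\mathbf P^1$, called *horizontal*, and the components of the $X_i$, called *vertical*. Let $m_D$ be the multiplicity of a vertical divisor $D$ in its fibre. Let $U$ be the complement of the boundary.

Over $\mathbf Q$, rational points are dense in the Brauer–Manin set of a rationally connected fibration over $\mathbf P^1$ whose non-split fibres lie over rational points, provided the same holds for its smooth fibres [HW]. It holds for compactifications of torsors under tori [Sa]. Hence we may fix $x_0\in U(\mathbf Q)$.

**2.1.2. The fan.** Over the local ring of a point of $\mathbf P^1(\overline{\mathbf Q})$, the variety $\overline X$ is a proper regular torus embedding. By [KKMS, Ch. IV, §3], it is given by a regular fan supported on a half-space. The rays correspond to the horizontal divisors and the components of the fibre. The cones correspond to the sets of these divisors that have a common point. At points of $C$ the embedding is a product, so $U\to C$ is a $T$-torsor.

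Since $\operatorname{Pic}\overline C=0$, we have $\overline U\simeq\overline C\times\overline T$. Let $M$ be the Galois module of invertible functions on $\overline U$ that take the value $1$ at $x_0$. There is an exact sequence
$$0\to M_0\to M\to X^*(\overline T)\to0,$$
where $M_0=\mathbf Z^r$ has basis $(t-t_i)/(t(x_0)-t_i)$. As $T$ is anisotropic, $M_0$ is the group of Galois invariants of $M$. Dually, we get an exact sequence of tori and an identification
$$1\to T\to S\to G=\mathbf G_m^r\to1,\qquad U=C\times_GS\subset S .$$

The order of vanishing along a geometric boundary component $\overline D$ is a vector $\nu_{\overline D}\in N=\operatorname{Hom}(M,\mathbf Z)$. Its image in $\mathbf Z^r$ is $0$ if $D$ is horizontal, and $m_D\mathbf e_i$ if $D\subset X_i$. Here $\mathbf e_1,\dots,\mathbf e_r$ is the standard basis and $\mathbf e_0=-\sum_{i\ge1}\mathbf e_i$.

The fan at $t_i$ is supported on the inverse image of $\mathbf R_{\ge0}\mathbf e_i$ in $N_{\mathbf R}$. These fans meet along the fan of the generic fibre, so together they form a simplicial fan in $N$.

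If $E_D$ is the field of constants of $D$, the vectors $\nu_{\overline D}$ of its geometric components define a homomorphism $\nu_D:\operatorname{Res}_{E_D/\mathbf Q}\mathbf G_m\to S$.

**2.1.3. Line bundles.** Let $\omega_T$ be an invariant volume form on $T$, and put $\omega=dt\wedge\omega_T$ on $U$. The toric formula for the canonical divisor gives
$$\operatorname{div}\omega=-2X_0-\sum_{D\text{ horizontal}}D+\sum_{D\text{ vertical}}(m_D-1)D .$$
Let $R=\sum e_DD$ be an effective divisor supported on the boundary, and let $\mathcal A$ be the set of boundary divisors with $e_D=0$. We call $R$ *admissible* if:

1. $e_D\ge m_D-1$ for every vertical $D$;
2. $\mathcal A$ contains a component of each $X_i$;
3. the vectors $\nu_{\overline D}$, for $D\in\mathcal A$, generate $N$.

Fix an admissible $R$, and put $X^\circ=X\setminus\operatorname{Supp}R$ and
$$L=R-\operatorname{div}\omega=2X_0+\sum\lambda_DD .$$
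Thus $\mathcal O(L)=\omega_X^{-1}(R)$ restricts to the anticanonical bundle of $X^\circ$. A horizontal $D$ has $\lambda_D\ge1$, with equality exactly when $D\in\mathcal A$. A vertical $D$ has $\lambda_D\ge0$, and lies in $\mathcal A$ exactly when $\lambda_D=0$ and $m_D=1$.

Let $\mathcal A_*$ consist of the horizontal members of $\mathcal A$, and $\mathcal A_i$ of those in $X_i$. We are now in the setting of 1.1.1. Choose any adelic metric on $\mathcal O(L)$. Its canonical section $s_L$ defines $H_v=\|s_L\|_v^{-1}$ on $U(\mathbf Q_v)$, and the height $H=\prod_vH_v$.

**2.1.4. Regular points.** Fix $\Sigma_0$ so large that all the preceding data, including the metric and the incidences among boundary components, spread out with good reduction over $\mathbf Z_{\Sigma_0}$. Write $\mathcal X^\circ$ for the model of $X^\circ$.

For $p\notin\Sigma_0$ and $x\in U(\mathbf Q_p)$, the class of $x$ in $S(\mathbf Q_p)/S(\mathbf Z_p)\subset N$ is
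$$\operatorname{val}_p(x)=\sum_{\overline D}n_{\overline D}(x)\,\nu_{\overline D}, \tag{2.1.5}$$
where $n_{\overline D}(x)\geq0$ is the intersection multiplicity. The vectors that occur span a cone of the fan, so $\operatorname{val}_p(x)$ determines all the $n_{\overline D}(x)$.

Call $x$ *regular at $p$* if it meets no boundary component, or if it meets exactly one geometric component, with multiplicity one, and this component belongs to a member of $\mathcal A$. In the second case, the component corresponds to a prime of degree one of $E_D$.

Consequently, for $\Sigma\supset\Sigma_0$, a point $x\in U(\mathbf Q)$ is regular outside $\Sigma$ if and only if its valuations outside $\Sigma$ are those of $\nu(\mathfrak a)=\prod\nu_D(\mathfrak a_D)$ for some configuration $(\pi(x),\mathfrak a)$. That configuration is unique, and
$$\prod_{p\notin\Sigma}H_p(x)=H(\mathfrak a). \tag{2.1.6}$$

### 2.2. The constants

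By condition 3, the module $\operatorname{Pic}\overline X{}^\circ$ is torsion-free and fits in an exact sequence
$$0\to M\to\bigoplus_{D\in\mathcal A}\operatorname{Ind}_{E_D}^{\mathbf Q}\mathbf Z\to\operatorname{Pic}\overline X{}^\circ\to0. \tag{2.2.1}$$
Taking invariants gives
$$0\to M_0\to\mathbf Z^{\mathcal A}\to\operatorname{Pic}X^\circ\to H^1(\mathbf Q,M)\to0, \tag{2.2.2}$$
so $\operatorname{Pic}X^\circ$ has rank $b$. Following [P, BT1, BT3], put
$$\alpha=\frac1{(b-1)!}\int_{\operatorname{Eff}(X^\circ)^\vee}e^{-\langle L,u\rangle}du,\qquad \beta=\#H^1(\mathbf Q,\operatorname{Pic}\overline X{}^\circ),$$
with $du$ normalised by the lattice dual to $\operatorname{Pic}X^\circ$.

Let $\mathcal L(s)$ be the Artin $L$-function of $\operatorname{Pic}\overline X{}^\circ$, and put $\mathcal L_*^\Sigma=\lim_{s\to1}(s-1)^b\mathcal L^\Sigma(s)$. The Tamagawa measure is
$$\tau=\mathcal L_*^\Sigma\prod_{v\in\Sigma}\tau_v\prod_{p\notin\Sigma}\mathcal L_p(1)^{-1}\tau_p,\qquad\tau_v=|\omega|_v/H_v.$$
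It does not depend on $\Sigma$. Counting points of $U$ and of the boundary modulo $p$, and using (2.2.1), gives $\tau_p(\mathcal X^\circ(\mathbf Z_p))=\mathcal L_p(1)+O(p^{-3/2})$. The rest of $X(\mathbf Q_p)$ has measure $O(p^{-2})$, because the density of $\tau_p$ vanishes along $R$. So $\tau$ is a finite measure on $X(\mathbf A)$, concentrated on $X^\circ(\mathbf A)$.

We write $X^\circ(\mathbf A)^{\rm Br}$ for the set of adelic points orthogonal to the algebraic Brauer group $\operatorname{Br}_1X^\circ$.

**Lemma 2.2.3.** *One has $\alpha=\alpha_0/\#H^1(\mathbf Q,M)$.*

*Proof.* By Borel's fixed point theorem, every effective divisor on $\overline X$ is linearly equivalent to an effective sum of boundary components and fibres. Averaging over the Galois group shows that $\mathcal A$ generates $\operatorname{Eff}(X^\circ)$.

The dual cone therefore consists of the $(u_D)\in\mathbf R_{\ge0}^{\mathcal A}$ for which the sums $\sum_{D\in\mathcal A_i}u_D$, $0\le i\le r$, have a common value $s$. On it, $\langle L,u\rangle=2s+\sum_{D\in\mathcal A_*}u_D$. With the measure normalised by the lattice of integer vectors, the integral is
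$$\int_0^\infty e^{-2s}\prod_{i=0}^r\frac{s^{k_i-1}}{(k_i-1)!}\,ds=(b-1)!\,\alpha_0 .$$
By (2.2.2), the dual of $\operatorname{Pic}X^\circ$ has index $\#H^1(\mathbf Q,M)$ in that lattice. ∎

Let $\mathfrak B$ be the group of characters $\eta$ of $S(\mathbf A)/S(\mathbf Q)$ such that $\eta\circ\nu_D=1$ for all $D\in\mathcal A$. Let $\operatorname{Sha}(S)$ be the Tate–Shafarevich group of $S$.

**Lemma 2.2.4.** *The group $\mathfrak B$ is finite, and $\beta=\#\mathfrak B\cdot\#\operatorname{Sha}(S)$. A point $(x_v)\in X^\circ(\mathbf A)$ with all $x_v\in U$ lies in $X^\circ(\mathbf A)^{\rm Br}$ if and only if $\prod_v\eta_v(x_v)=1$ for all $\eta\in\mathfrak B$.*

*Proof.* By (2.2.1), the homomorphism $\prod_{D\in\mathcal A}\nu_D$ is surjective with connected kernel. Its adelic image in $S(\mathbf A)/S(\mathbf Q)$ is therefore open and cocompact, so $\mathfrak B$ is finite.

Global duality for tori [Mi, Ch. I, §4] gives a functorial surjection from $H^2(\mathbf Q,M)$ onto the group of finite-order characters of $S(\mathbf A)/S(\mathbf Q)$. Its kernel is dual to $\operatorname{Sha}(S)$. For the tori $\operatorname{Res}_{E_D/\mathbf Q}\mathbf G_m$, the corresponding map is an isomorphism. Hence
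$$H^1(\mathbf Q,\operatorname{Pic}\overline X{}^\circ)=\ker\Big(H^2(\mathbf Q,M)\to\bigoplus_{D\in\mathcal A}H^2(E_D,\mathbf Z)\Big)$$
surjects onto $\mathfrak B$, with kernel of order $\#\operatorname{Sha}(S)$.

Since $\operatorname{Pic}\overline U=0$, cup product with the inclusion $U\subset S$ identifies $H^2(\mathbf Q,M)$ with $\operatorname{Br}_1U/\operatorname{Br}\mathbf Q$. The displayed map then becomes the residue map, up to sign (see [Sa, §§6, 9]). Its kernel is thus $\operatorname{Br}_1X^\circ/\operatorname{Br}\mathbf Q$. Evaluating such a class at $x_v$ is the local duality pairing that defines $\eta_v$. ∎

Enlarge $\Sigma_0$ so that $\mathfrak B$ is unramified outside it. By (2.1.5), we then have $\eta_p(x)=1$ for $\eta\in\mathfrak B$, $p\notin\Sigma_0$ and $x\in\mathcal X^\circ(\mathbf Z_p)\cap U(\mathbf Q_p)$.

### 2.3. Points near the boundary

We show that few rational points are close to the boundary, or irregular at a large prime.

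For each $v$, choose a function $H'_v\ge1$ on $U(\mathbf Q_v)$ comparable to a local height for $\sum\lambda_DD$. We take it with values in the powers of $p$ if $v=p$, and in the powers of $2$ if $v=\infty$. Outside $\Sigma_0$ we use the model.

For $x\in U(\mathbf Q)$, represent $\pi(x)$ by a primitive vector $\mathbf z\in\mathbf Z^2$. Let $m(x)$ be the product of the $H'_v(x)$ over $v\in\Sigma_0$ and over the primes where $x$ is irregular. Let $n(x)$ be the product over the remaining primes. Then
$$H(x)\asymp|\mathbf z|^2\,m(x)\,n(x).$$
Put $\Theta(x)=m(x)J(\mathbf z)$.

**Proposition 2.3.1.** (a) *If $x$ is irregular at $p\notin\Sigma_0$, then $\Theta(x)\ge p$.*

(b) *For each place $v$ and each $w$, the rational points with $\Theta(x)\le w$ lie in a compact subset of $U(\mathbf Q_v)$.*

(c) *For $B\ge2$, one has $\sum_{H(x)\le B}\Theta(x)^{1/8}\ll B(\log B)^{b-1}$.*

*Proof.* Put $j_p=v_p(\prod_i\ell_i(\mathbf z))$ and write $H'_p(x)=p^k$. By 2.1.3, the point $x$ is regular at $p\notin\Sigma_0$ exactly when $j_p+k\le1$. Such a prime divides at most one $\ell_i(\mathbf z)$. So at an irregular prime, either $p\mid m(x)$ or $p^2$ divides some $\ell_i(\mathbf z)$. This proves (a).

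A bound on $\Theta(x)$ bounds the local height at $v$ of $\sum\lambda_DD+\sum X_i$. The support of this effective divisor is the whole boundary, which proves (b).

For (c), fix $t=\pi(x)$. Divide $U_t(\mathbf Q_v)$ into *cells* by prescribing $H'_v$ and the valuation vector in $N_{\mathbf R}$. At places of $\Sigma_0$, prescribe only a unit cube containing that vector; at infinity the valuation is $-\log|\cdot|$. Two points of a cell differ by an element of a fixed compact subset of $T(\mathbf Q_v)$, which is $T(\mathbf Z_p)$ outside $\Sigma_0$. Since $T(\mathbf Q)$ is discrete in $T(\mathbf A)$, every product of cells contains $O(1)$ rational points.

If $H'_p=p^k$, the valuation vector has size $O(1+k+j_p)$ and lies in an affine space of dimension $\dim T$. There are therefore $O((1+k+j_p)^{\dim T})$ such cells, uniformly in $p$. At infinity, the same holds with $\log J(\mathbf z)$ in place of $j_p$. For $p\notin\Sigma_0$, the number of regular cells is at most
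$$1\ \text{ if }(j_p,k)=(0,0),\qquad \rho_*(p)\ \text{ if }(j_p,k)=(0,1),\qquad \rho_i(p)\ \text{ if }(j_p,k)=(1,0),\ p\mid\ell_i(\mathbf z).$$

It follows that the number of rational points above $t$ with $m(x)=m$ and $n(x)=n$ is $O(a_t(m)\rho_*(n))$. Here $\sum a_t(m)m^{-s}$ is the product of the local series bounding the number of cells, with the terms $(j_p,k)=(0,1)$ omitted outside $\Sigma_0$. At $s=5/8$, its factor at $p\notin\Sigma_0$ is

- $1+O(p^{-5/4})$ if $j_p=0$;
- $\rho_i(p)+O(p^{-5/8})$ if $j_p=1$ and $p\mid\ell_i(\mathbf z)$;
- $O(j_p^{\dim T})$ otherwise.

Including the places of $\Sigma_0$, we obtain
$$\sum_ma_t(m)m^{-5/8}\ll J(\mathbf z)^{1/8}\prod_iF_i(|\ell_i(\mathbf z)|),$$
for fixed multiplicative functions $0\le F_i\le d^A$ with $F_i(p)=\rho_i(p)+O(p^{-1/2})$.

The height condition implies $mn\le Z$, where $Z\asymp B/|\mathbf z|^2$. If $k_*\ge1$, use $\sum_{n\le Z/m}\rho_*(n)\ll (Z/m)(\log B)^{k_*-1}$. If $k_*=0$, then $n=1$, and we use $1\le(Z/m)^{3/4}$. The fibre above $t$ thus contributes at most a constant times
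$$J(\mathbf z)^{1/4}\prod_iF_i(|\ell_i(\mathbf z)|)\times\begin{cases}Z(\log B)^{k_*-1}&\text{if }k_*\ge1,\\ Z^{3/4}&\text{if }k_*=0.\end{cases}$$
Summing over dyadic ranges of $|\mathbf z|\ll\sqrt B$ by Lemma 1.2.1 gives $O(B(\log B)^{k_*+\kappa})$ in both cases. ∎

### 2.4. Harmonic analysis on the fibres and the asymptotic formula

Fix $\Sigma\supset\Sigma_0$ and put
$$\mathcal Q=S(\mathbf A)\Big/S(\mathbf Q)\prod_{p\notin\Sigma}S(\mathbf Z_p),\qquad \mathcal Q_0=G(\mathbf A)\Big/G(\mathbf Q)\prod_{p\notin\Sigma}G(\mathbf Z_p).$$
Near the identity, the natural map $\varpi:\mathcal Q\to\mathcal Q_0$ is $S(\mathbf Q_\Sigma)\to G(\mathbf Q_\Sigma)$. So $\varpi$ is open, and its kernel $\mathcal K$ is locally isomorphic to $T(\mathbf Q_\Sigma)$.

Since $T$ is anisotropic, the maximal split subtorus of $S$ is isogenous to $G$. Let $A_S$ be the identity component of its group of real points. Then $\varpi$ is the product of the isomorphism $A_S\to\mathbf R_{>0}^r$ and a homomorphism $\mathcal Q^1\to\mathcal Q_0^1$ between the compact norm-one subgroups. Hence $\mathcal K$ is compact, and the image of $\varpi$ has finite index $j$.

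For $t\in C(\mathbf Q_\Sigma)\subset G(\mathbf Q_\Sigma)$, write $[t]$ for its class in $\mathcal Q_0$, and put
$$\mathcal Z=\{(t,q)\in C(\mathbf Q_\Sigma)\times\mathcal Q:\ \varpi(q)=[t]^{-1}\}.$$
This is a principal $\mathcal K$-bundle over an open and closed subset $C'$ of $C(\mathbf Q_\Sigma)$. Let $\mu$ be the measure on $\mathcal Z$ given by $dt$ on the base and the invariant probability measure on each fibre. A configuration $(t,\mathfrak a)$ defines the point $(t,\nu(\mathfrak a))$ of $\mathcal Z$.

**Proposition 2.4.1.** *For $\Phi\in C_c(\mathcal Z)$,*
$$\lim_{B\to\infty}\frac1{B(\log B)^{b-1}}\sum_{\substack{(t,\mathfrak a)\\H(\mathfrak a)\le B}}\Phi(t,\nu(\mathfrak a))=\alpha_0\sigma_\Sigma\Lambda_\Sigma\,j\sum_{\eta\in\mathfrak B}\int_{\mathcal Z}\Phi(t,q)\,\eta(q)\,d\mu .$$

*Proof.* By Theorem 1.1.3 with $\chi=1$, the normalised counting measures are bounded above each compact subset of $C(\mathbf Q_\Sigma)$. By the Stone–Weierstrass theorem, it therefore suffices to treat $\Phi(t,q)=g(t)\chi(q)$, where $\chi$ is a character of $\mathcal Q$.

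Twisting $\chi$ by a character of $\mathcal Q_0$ only changes $g$. So we may assume that $\chi$ is trivial on $A_S$. The characters $\chi_D=\chi\circ\nu_D$ are then normalised and unramified outside $\Sigma$, and Theorem 1.1.3 gives the limit $\alpha_0\sigma_\Sigma\Lambda_\Sigma I(g,\chi)$.

A character $\psi$ of $\mathcal Q_0$ is a family $(\psi_0,\dots,\psi_r)$ of Hecke characters of $\mathbf Q$, unramified outside $\Sigma$, with product $1$. It satisfies $\psi([t])=\prod_{i\ge1}\psi_{i,\Sigma}(t-t_i)$. By 2.1.2, the character $\psi\circ\varpi\circ\nu_D$ is trivial for $D\in\mathcal A_*$, and equals $\psi_i\circ N_{E_D/\mathbf Q}$ for $D\in\mathcal A_i$. Thus $\Psi(\chi)$ is the set of $\psi$ such that $\psi\circ\varpi=\chi\eta$ for some $\eta\in\mathfrak B$.

Fix $\eta$. If $\chi\eta$ is nontrivial on $\mathcal K$, there is no such $\psi$, and $\int g\chi\eta\,d\mu=0$. Otherwise there are exactly $j$ of them. They agree at $[t]^{-1}$ for $t\in C'$, and their sum vanishes there for $t\notin C'$. Their total contribution to $I(g,\chi)$ is therefore $j\int g\chi\eta\,d\mu$. ∎

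Let $U(\mathbf Q_\Sigma)^{\mathfrak B}$ be the set of points at which $\eta_\Sigma=1$ for all $\eta\in\mathfrak B$.

**Proposition 2.4.2.** *For $\phi\in C_c(U(\mathbf Q_\Sigma))$,*
$$\lim_{B\to\infty}\frac1{B(\log B)^{b-1}}\sum_{\substack{x\in U(\mathbf Q),\ H(x)\le B\\ x\text{ regular outside }\Sigma}}\phi(x)=\alpha\beta\,\sigma_\Sigma\,\mathcal L_*^\Sigma\int_{U(\mathbf Q_\Sigma)^{\mathfrak B}}\phi\prod_{v\in\Sigma}d\tau_v .$$

*Proof.* The map $\theta:U(\mathbf Q_\Sigma)\to\mathcal Z$, $x\mapsto(\pi(x),[x]^{-1})$, is a local homeomorphism. Let $\Phi\in C_c(\mathcal Z)$ be obtained by summing $\phi$ over its fibres.

The equality $\theta(x)=(t,\nu(\mathfrak a))$ says that $x$ comes from a point of $S(\mathbf Q)$ above $t$ whose valuations outside $\Sigma$ are those of $\nu(\mathfrak a)$. By 2.1.4, the sum in Proposition 2.4.1 is therefore the sum of $\phi(x)$ over the rational points that are regular outside $\Sigma$ and satisfy $\prod_{p\notin\Sigma}H_p(x)\le B$.

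Give $\mathcal K$ the measure induced by $|\omega_T|_\Sigma$. Unfolding the integral over $\mathcal Z$ shows that the normalised limit of this sum is
$$\alpha_0\sigma_\Sigma\Lambda_\Sigma\,\frac{j\,\#\mathfrak B}{\operatorname{vol}\mathcal K}\int_{U(\mathbf Q_\Sigma)^{\mathfrak B}}\phi\,|\omega|_\Sigma .$$

We compute the constant. Put $l_T=L^\Sigma(1,X^*(\overline T))$. Use the standard volume form on $G$, and its product with $\omega_T$ on $S$. Since $S$ and $G$ have the same rational characters, their Tamagawa numbers are
$$\operatorname{Tam}(S)=\frac{\operatorname{vol}\mathcal Q^1}{l_T\,\delta_\Sigma^r},\qquad 1=\operatorname{Tam}(G)=\frac{\operatorname{vol}\mathcal Q_0^1}{\delta_\Sigma^r}.$$
As $\operatorname{vol}\mathcal Q^1=\operatorname{vol}\mathcal K\cdot\operatorname{vol}\mathcal Q_0^1/j$, we get $\operatorname{vol}\mathcal K=j\,l_T\operatorname{Tam}(S)$. By (2.2.1), $\Lambda_\Sigma/l_T=\mathcal L_*^\Sigma$. Ono's formula [O] states that $\operatorname{Tam}(S)=\#H^1(\mathbf Q,M)/\#\operatorname{Sha}(S)$. With Lemmas 2.2.3 and 2.2.4, the constant in front of the integral becomes $\alpha\beta\sigma_\Sigma\mathcal L_*^\Sigma$.

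Finally, we may assume $\phi\ge0$. By a partition of unity, we may also assume that $\prod_{v\in\Sigma}H_v$ is as close to a constant as we wish on the support of $\phi$. Rescaling $B$ then replaces the partial height by $H$, and $|\omega|_\Sigma$ by $\prod_{v\in\Sigma}\tau_v$. ∎

**Theorem 2.4.3.** *Let $X$ be as in 2.1.1, let $R$ be admissible, and let $H$ be the height defined by any adelic metric on $\omega_X^{-1}(R)$. Put $b=\operatorname{rk}\operatorname{Pic}X^\circ$. For every continuous function $\phi$ on $X(\mathbf A)$,*
$$\lim_{B\to\infty}\frac1{B(\log B)^{b-1}}\sum_{\substack{x\in U(\mathbf Q)\\ H(x)\le B}}\phi(x)=\alpha\beta\int_{X^\circ(\mathbf A)^{\rm Br}}\phi\,d\tau .$$
*In particular, $N_U(B)\sim\alpha\beta\,\tau(X^\circ(\mathbf A)^{\rm Br})\,B(\log B)^{b-1}$, and the constant is positive.*

*Proof.* By Proposition 2.3.1(c), the normalised counting measures are bounded. So we may assume that $0\le\phi\le1$ and that $\phi$ depends on finitely many places. Given $\varepsilon>0$, the same proposition provides $w$ such that the points with $\Theta(x)>w$ have normalised mass at most $\varepsilon$, for all $B\ge2$.

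Choose $\Sigma$ containing $\Sigma_0$, the primes up to $w$, and the places on which $\phi$ depends. Take it so large that:

- $\sigma_\Sigma$ and $\prod_{p\notin\Sigma}\mathcal L_p(1)^{-1}\tau_p(\mathcal X^\circ(\mathbf Z_p))$ are within $\varepsilon$ of $1$;
- the complement of $\Omega=X(\mathbf Q_\Sigma)\times\prod_{p\notin\Sigma}\mathcal X^\circ(\mathbf Z_p)$ has $\tau$-measure at most $\varepsilon$.

By Proposition 2.3.1(b), there is $\xi\in C_c(U(\mathbf Q_\Sigma))$ with $0\le\xi\le1$ that equals $1$ at all rational points with $\Theta(x)\le w$ and satisfies $\int(1-\xi)\,d\tau\le\varepsilon$. These rational points are regular outside $\Sigma$, by Proposition 2.3.1(a).

Up to $O(\varepsilon)$, the normalised sum in the theorem is therefore that of Proposition 2.4.2 for $\xi\phi$. On $\Omega$, the Brauer–Manin condition is almost everywhere equivalent to $(x_v)_{v\in\Sigma}\in U(\mathbf Q_\Sigma)^{\mathfrak B}$, by Lemma 2.2.4 and the remark after it. So the limit in Proposition 2.4.2 is $\alpha\beta\int_{X^\circ(\mathbf A)^{\rm Br}}\phi\,d\tau+O(\varepsilon)$. The implied constants do not depend on $\varepsilon$, which proves the formula.

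The Brauer–Manin set is open in $X^\circ(\mathbf A)$ and contains $x_0$, so it has positive measure. ∎

## 3. Applications

### 3.1. Pencils with reduced fibres

For every $X$ as in 2.1.1, the divisor $R=\sum_{D\text{ vertical}}(m_D-1)D$ is admissible. Indeed, $\pi$ has a section over $\overline{\mathbf Q}$, so each fibre has a component of multiplicity one. The vectors of these components map onto the $\mathbf e_i$. The horizontal vectors generate the kernel of $N\to\mathbf Z^r$, since the generic fibre is smooth and complete.

If the fibres are reduced, then $R=0$ and $X^\circ=X$. Also $\operatorname{Br}_1X=\operatorname{Br}X$, because $\overline X$ is rational. Theorem 2.4.3 gives the following.

**Theorem 3.1.1.** *Let $X$ be as in 2.1.1, and assume that the fibres of $\pi$ are reduced. Then the Manin–Peyre formula $(*)$ holds on $U$ for every anticanonical height. The points of $U(\mathbf Q)$, ordered by height, are equidistributed in $X(\mathbf A)^{\rm Br}$ for the Tamagawa measure.*

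**Corollary 3.1.2.** *Let $a\in\mathbf Q^\times$ be a non-square, and let $P(y,z)$ be a product of $2k\ge4$ pairwise non-proportional rational linear forms. Let $X\to\mathbf P^1$ be the smooth conic bundle surface*
$$x_1^2-ax_2^2=P(y,z)\,x_0^2 .$$
*For every anticanonical height,*
$$\#\{x\in X(\mathbf Q):H(x)\le B\}\sim\alpha(X)\beta(X)\,\tau\big(X(\mathbf A)^{\rm Br}\big)\,B\log B .$$

*Proof.* The norm-one torus of $\mathbf Q(\sqrt a)$ acts on $x_1+\sqrt a\,x_2$, and the fibres are reduced. The rational points outside $U=\{x_0P\neq0\}$ are the $2k$ singular points of the fibres. In particular $X(\mathbf Q)\neq\emptyset$. There is one horizontal boundary divisor and each $X_i$ is irreducible over $\mathbf Q$, so $b=2$. ∎

### 3.2. Norm form hypersurfaces

Let $K$ be a number field of degree $n\ge3$, and let $a$ be the degree of its largest subfield that is abelian over $\mathbf Q$. Let $P(y,z)$ be a product of $n$ pairwise non-proportional rational linear forms. Choose a basis of $K$, and consider
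$$V:\ N_{K/\mathbf Q}(\mathbf x)=P(y,z)\quad\text{in }\mathbf P^{n+1},\qquad V^\circ=V\setminus\{y=z=0\}.$$
Since $P$ is separable, $V^\circ$ is smooth. Its complement has codimension two. Hence $V$ is normal, and $\omega_V^{-1}=\mathcal O(2)$ is ample.

**Theorem 3.2.1.** *The number of points of $V(\mathbf Q)$ of naive height at most $B$ is asymptotic to*
$$\tfrac12\,a^{\,n-2}\,\tau\big(V^\circ(\mathbf A)^{\rm Br}\big)\,B^2,$$
*where $\tau$ is the Tamagawa measure attached to the square of the naive height. The constant is positive, and the points are equidistributed in $V^\circ(\mathbf A)^{\rm Br}$.*

*Proof.* Theorem 2.4.3 allows every adelic metric, so we may change coordinates and assume that $P$ is a constant multiple of $\ell_0\cdots\ell_{n-1}$. The norm-one torus $T$ of $K$ is anisotropic, and acts on $V$ by multiplication on $\mathbf x$.

Let $f:X\to V$ be obtained by blowing up the ideal $(y,z)$ and then applying functorial resolution of singularities [Ko]. It is $T$-equivariant and is an isomorphism over $V^\circ$. Over $C$, the blow-up is the family $N_{K/\mathbf Q}(\mathbf x)=P(t,1)z^n$ in $\mathbf P^n\times C$, which is geometrically a product. Hence $\pi=y/z:X\to\mathbf P^1$ is smooth over $C$.

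The open set $U$ is $\{P\ne0\}$. The only rational points of $V\setminus U$ are the $n$ points $\mathbf x=\ell_i=0$. They lie in $V^\circ$, so $X$ satisfies 2.1.1.

Write $(y,z)\mathcal O_X=\mathcal O_X(-Z)$. Up to a constant, $\omega$ is the Poincaré residue form, and its divisor on $V$ is $-2\{z=0\}$. Put
$$L=2f^*\{z=0\}=2X_0+2Z,\qquad R=L+\operatorname{div}\omega .$$
Every horizontal boundary divisor lies in $Z$, and so has $e_D\ge1$. A vertical one has $e_D=2\operatorname{ord}_DZ+m_D-1$. The fibres are reduced on $V^\circ$. Thus $R$ is effective, $X^\circ=V^\circ$, and conditions 1 and 2 of 2.1.3 hold. The set $\mathcal A$ consists of the $n$ divisors $D_i=\{\ell_i=0\}$, each with field of constants $K$. So $b=1$ and $\alpha_0=1/2$.

The coordinates $\mathbf x/\ell_0$ and $\ell_i/\ell_0$, for $1\le i\le n-2$, identify $S$ with $\operatorname{Res}_{K/\mathbf Q}\mathbf G_m\times\mathbf G_m^{n-2}$. In these coordinates,
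$$\nu_{D_{n-1}}(u)=(u;1,\dots,1),\qquad \nu_{D_i}(u)=(u;1,\dots,Nu,\dots,1)\quad(1\le i\le n-2),$$
$$\nu_{D_0}(u)=\big(u/Nu;\ 1/Nu,\dots,1/Nu\big).$$
Condition 3 follows from the first two formulas. Since $M$ is a permutation module, $H^1(\mathbf Q,M)$ and $\operatorname{Sha}(S)$ vanish. Hence $\alpha=1/2$.

The group $\mathfrak B$ consists of the characters $(1;\psi_1,\dots,\psi_{n-2})$ with $\psi_i\circ N_{K/\mathbf Q}=1$. By class field theory there are $a$ choices for each $\psi_i$, so $\beta=a^{n-2}$. It remains to apply Theorem 2.4.3 to $\mathcal O(L)=f^*\mathcal O(2)$, with $B^2$ in place of $B$. ∎

## Appendix. Linear correlations

We put Matthiesen's theorem in the form used in §1.3. A related deduction for non-negative frobenian functions is in [LM].

For a multiplicative function $h$, put
$$S_h(x;q,a)=\frac qx\sum_{\substack{n\le x\\ n\equiv a\ (q)}}h(n),\qquad \mathcal E_h(x;q)=\frac1{\log x}\,\frac q{\varphi(q)}\prod_{p\le x,\ p\nmid q}\Big(1+\frac{|h(p)|}p\Big).$$
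The class $\mathcal F$ of [M2] consists of the multiplicative $h:\mathbf N\to\mathbf C$ such that:

1. $|h(p^k)|\le A^k$ for some $A$, and $h(n)\ll_\varepsilon n^\varepsilon$;
2. $\sum_{p\le x}|h(p)|\log p\gg x$ for large $x$;
3. for every $A$, one has $S_h(x';q,a)=S_h(x;q,a)+o(\mathcal E_h(x;q))$, uniformly for $x(\log x)^{-A}<x'<x$, for $(a,q)=1$, and for $q<(\log x)^A$ divisible by all primes below $\log\log x$.

**Theorem A.1** (Matthiesen [M2, Theorem 2.1]). *Let $h_0,\dots,h_r\in\mathcal F$. Let $\phi_0,\dots,\phi_r:\mathbf Z^2\to\mathbf Z$ be affine, with pairwise independent linear parts. Let $\mathfrak K\subset[-1,1]^2$ be convex, of positive area, with $0<\phi_i\le Y$ on $Y\mathfrak K$ for large $Y$.*

*For every $\varepsilon>0$ there are constants $B_1,B_2>0$ and integers $W=W(Y)\le(\log Y)^{B_1}$, eventually divisible by each fixed prime, such that*
$$\frac1{\operatorname{vol}(Y\mathfrak K)}\sum_{\mathbf n\in\mathbf Z^2\cap Y\mathfrak K}\prod_ih_i(\phi_i(\mathbf n))=\int_{\widehat{\mathbf Z}^2}\prod_i\mathbf 1_{w_i\le(\log Y)^{B_2}}\,h_i(w_i)\,S_{h_i}\Big(Y;W,\frac{\phi_i(\mathbf n)}{w_i}\Big)d\mathbf n$$
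*up to an error of at most $(\varepsilon+o(1))\prod_i\mathcal E_{h_i}(Y;1)$. Here $w_i=\prod_{p\mid W}p^{v_p(\phi_i(\mathbf n))}$.*

The integral is the finite sum over residue classes in [M2], rewritten. By its construction ([M1, Proposition 5.1] and [M2, §2]), the modulus $W$ also satisfies, for each fixed $q$,
$$S_{h_i}(Y;qW,a)=S_{h_i}(Y;W,a)+o(\mathcal E_{h_i}(Y;W))\quad\text{uniformly for }(a,qW)=1. \tag{A.1.1}$$

We return to the notation of Section 1. For $p\notin\Sigma$ put
$$\gamma_p=\prod_{i=0}^r\Big(1-\frac1p\Big)^{-1}\Big(1+\frac{\rho_i(p)}p\Big)^{-1}\int_{\mathbf Z_p^2}\prod_{i=0}^r\rho_i\big(p^{v_p(\ell_i(\mathbf z))}\big)\,d\mathbf z .$$
The integral is $1+\sum_i(\rho_i(p)-1)/p+O(p^{-2})$, so $\gamma_p=1+O(p^{-2})$. Fix an integer $Q$ whose prime factors are the primes of $\Sigma$, and which is divisible by the conductors of all elements of the sets $\Psi_i$.

**Proposition A.2.** *Assume that every $i$ is in case (b) of Lemma 1.2.2. Let $\phi_i:\mathbf Z^2\to\mathbf Z$ be obtained from the $\ell_i$ by a common affine substitution invertible over $\mathbf Z_\Sigma$, followed by multiplication by $\Sigma$-units. Suppose that each $\phi_i$ is constant and invertible modulo $Q$. Let $\mathfrak K$ be a compact convex set of positive area on which their linear parts are positive. Then*
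$$\lim_{Y\to\infty}\frac1{Y^2(\log Y)^\kappa}\sum_{\mathbf n\in\mathbf Z^2\cap Y\mathfrak K}\prod_if_i(\phi_i(\mathbf n))=\operatorname{vol}\mathfrak K\prod_{p\notin\Sigma}\gamma_p\prod_{i=0}^r\Big(\frac{c_i}{\delta_\Sigma(k_i-1)!}\sum_{\psi\in\Psi_i}\psi(\phi_i(0))\Big).$$
*The same holds if $Y\mathfrak K$ is translated by a fixed vector.*

*Proof.* A fixed translation changes the sum by $O(Y^{1+\varepsilon})$. After rescaling, we may assume that $\mathfrak K$ is as in Theorem A.1.

Let $q\le(\log x)^A$ be divisible by the primes of $\Sigma$, and let $\psi$ be a character modulo $q$. The Dirichlet series of $f_i\overline\psi$ is
$$G_{q,\psi}(s)\prod_{D\in\mathcal A_i}L\big(s,\chi_D\cdot(\psi\circ N_{E_D/\mathbf Q})^{-1}\big).$$
The Euler product $G_{q,\psi}$ is holomorphic for $\operatorname{Re}s>1/2$. It is $O(q)$ for $\operatorname{Re}s\ge3/4$, and $O((\log 3q)^{O(1)})$ within distance $1/(4\log3q)$ of $s=1$. The $L$-functions have conductors $O(q^{O(1)})$. Their product has a pole at $1$ for only finitely many primitive $\psi$, and that pole has order $k_i$ exactly when $\psi\in\Psi_i$. In this case $f_i\overline\psi=\rho_i$ on the integers prime to $q$.

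Perron's formula, the convexity bound and orthogonality of characters therefore give, for $(a,q)=1$,
$$S_{f_i}(x;q,a)=\mathcal E_i'(x;q)\Big(\sum_{\psi\in\Psi_i,\ \operatorname{cond}\psi\,\mid\,q}\psi(a)+O\big((\log x)^{-1/2}\big)\Big), \tag{A.2.1}$$
where
$$\mathcal E'_i(x;q)=\frac q{\varphi(q)}\,\frac{c_i(\log x)^{k_i-1}}{(k_i-1)!}\prod_{p\mid q}\Big(1+\frac{\rho_i(p)}p\Big)^{-1}\asymp\mathcal E_{f_i}(x;q).$$
This proves condition 3 for $f_i$. Condition 1 is clear. Condition 2 follows from $|f_i(p)|=\rho_i(p)$ and the prime ideal theorem. So Theorem A.1 applies.

By (A.1.1), and (A.2.1) with modulus $QW$, we have
$$S_{f_i}(Y;W,a)=\mathcal E_i'(Y;W)\Big(\sum_{\psi\in\Psi_i}\psi(a)+o(1)\Big).$$
For $\psi\in\Psi_i$, we also have $f_i(w_i)\,\psi(\phi_i(\mathbf n)/w_i)=\rho_i(w_i)\,\psi(\phi_i(0))$. Without the truncation $w_i\le(\log Y)^{B_2}$, the integral in Theorem A.1 thus equals $\prod_i\sum_{\psi\in\Psi_i}\psi(\phi_i(0))+o(1)$ times
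$$\prod_i\mathcal E'_i(Y;W)\int_{\widehat{\mathbf Z}^2}\prod_i\rho_i(w_i)\,d\mathbf n=(\log Y)^\kappa\prod_i\frac{c_i}{\delta_\Sigma(k_i-1)!}\prod_{p\mid W,\ p\notin\Sigma}\gamma_p .$$
The truncation changes this by $O((\log Y)^{\kappa-B_2/2+o(1)})$, because for each $j$
$$\int_{\widehat{\mathbf Z}^2}w_j^{1/2}\prod_i\rho_i(w_i)\,d\mathbf n\le\prod_{p\mid W}\big(1+O(p^{-1/2})\big)=(\log Y)^{o(1)}.$$
Finally, $\prod_i\mathcal E_{f_i}(Y;1)\ll(\log Y)^\kappa$, and every fixed prime eventually divides $W$. Letting $Y\to\infty$ and then $\varepsilon\to0$ proves the proposition. ∎
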